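\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\mH}{\mathcal H}
\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}
\newcommand{\mK}{\mathcal K}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Super-exponential near-eigenwavenumbers]{Super-exponential near-eigenwavenumbers for Lipschitz transmission problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Lipschitz obstacle in $\R^3$ is constructed for which the solution operator of the Helmholtz transmission problem has norm at least $\exp(k^p)$ along a sequence of wavenumbers $k\to\infty$. Here $p$ is any prescribed number, and the two materials are homogeneous, isotropic and lossless, with a large but fixed contrast. The exponential bound of Burq and Bellassoued for smooth interfaces therefore fails for Lipschitz interfaces, and so does every bound with a fixed power of $k$ in the exponent. The same obstacle violates the logarithmic law of local energy decay. It also gives a two-phase heat equation which is not null controllable, even if the control acts everywhere outside a thin tube.
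\end{abstract}

\keywords{Transmission problem, Lipschitz interface, Resolvent estimate, Quasimode, Surface wave, Null controllability}
\maketitle

\section{Introduction}

This paper shows that the Helmholtz transmission problem across a Lipschitz interface can be far closer to singular than it can be across any smooth interface.

Helsing and Ros\'en \cite{HR} prove well-posedness for this problem, and for its Maxwell counterpart, on all Lipschitz interfaces and for a wide range of materials. They then build boundary integral equations (BIEs) which are invertible whenever the underlying problem is, and they monitor condition numbers under wavenumber sweeps to look for eigenwavenumbers. Their theorems are qualitative. In a computation, however, a wavenumber at which the inverse is huge cannot be told from one at which it does not exist. We therefore ask how large the inverse can be.

For smooth geometry the answer is known. Burq \cite{Bu} proved the bound $Ce^{Ck}$ for every smooth impenetrable obstacle, and Bellassoued \cite{Be} did so for smooth penetrable obstacles. Whispering gallery modes show that polynomial bounds fail \cite{PV}. For Lipschitz interfaces, polynomial bounds hold for star-shaped obstacles with a favourable ordering of the materials \cite{MS}, and for all obstacles outside a small set of wavenumbers \cite{LSW}. When only the zero order coefficient jumps, the bound $\exp(Ck^{4/3}\log k)$ holds whatever the interface \cite{KV,Sh}. We know of no general bound, and of no earlier super-exponential example, when the leading coefficient jumps across a Lipschitz interface. The recent counterexample \cite{CS} to Kenig's conjecture concerns a different, static phenomenon in the boundary $L_2$ norm. Here everything takes place in the energy norm.

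Our main results, stated in Section~\ref{sec:main}, show that the inverse can grow like $\exp(k^p)$ for any $p$. No choice of integral equation can remove this growth. Indeed, if a BIE is the transmission problem composed with an ansatz for the fields, as in \cite{HR}, then
\[
 \|\text{PDE}^{-1}\|\le \|\text{Ansatz}\|\,\|\text{BIE}^{-1}\|,
\]
and the usual layer potentials are polynomially bounded in $k$. This contrasts with the spurious quasi-resonances of \cite{HMS}, which belong to the formulation.

The obstacle is a cylinder with a sequence of corrugated rings, each of which traps one wave. We make the following comments on the construction.
\begin{itemize}
\item A fine grating on the interface supports a \emph{carrier}. This is a surface wave which oscillates rapidly around the ring, decays at the same rapid rate away from the grating, and loses little along it. Carriers are scalar relatives of the spoof plasmons in \cite{PMG}. See Section~\ref{sec:carrier}.
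\item Exponentially small bumps in the field of a carrier act as dipoles of adjustable strength. Proposition~\ref{prop:absorb} uses them to cancel unwanted sources. Passing from propagation of smallness to controls by duality, and iterating, follows Lebeau and Robbiano \cite{LR}.
\item The field of the carrier itself is removed by handing over to a second carrier which oscillates faster. The idea of repeatedly exchanging one mode for another comes from Pli\'s \cite{Pl}, Miller \cite{Mi} and Meshkov \cite{Me}. They absorb the errors in variable coefficients. Here the coefficients take two values, unique continuation holds, and only a Lipschitz graph is at our disposal.
\item Each stage multiplies the size of the ring by $4$ and the exponent of the error by $4K$, where $K$ is arbitrary. The Lipschitz constant does not depend on the number of stages. See Sections~\ref{sec:geometry} and \ref{sec:induction}.
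\end{itemize}
The paper ends with a remark on the cases which the construction does not reach.

\section{Near-eigenwavenumbers}\label{sec:main}

This section states the results and reduces them to the construction of one ring. Let $\Omega^+\subset\R^3$ be a bounded Lipschitz domain with connected exterior $\Omega^-$, and fix $\hat\epsilon>0$ and $\hat k>0$. Let $\sigma$ and $n$ be constant in each of $\Omega^\pm$, with
\[
 \sigma^-/\sigma^+=\hat\epsilon,\quad \min\sigma=1,\qquad n^+/n^-=\hat k^2,\quad\max n=1 .
\]
The \emph{contrast} is $\sigma_0=\max(\hat\epsilon,1/\hat\epsilon)$. For $k>0$ put $k_\pm=k\sqrt{n^\pm}$, and consider
\begin{equation}\label{eq:tp}
\begin{cases}
 u^+-u^-=g_0,\quad \pd_\nu u^+-\hat\epsilon\,\pd_\nu u^-=g_1, &\text{on }\pd\Omega,\\
 \Delta U^\pm+k_\pm^2U^\pm=0, &\text{in }\Omega^\pm,
\end{cases}
\end{equation}
with $U^-$ outgoing. Here $u^\pm$ are the traces of $U^\pm$. This problem is well posed for every $k>0$; compare \cite[Sec.~6]{HR}. Let $\mathcal S(k)$ be the norm of its solution map
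\[
 H^{1/2}(\pd\Omega)\times H^{-1/2}(\pd\Omega)\to H^1(\Omega^+)\times H^1(\Omega^-\cap B_R),
\]
where $B_R$ is a fixed large ball. The associated operator $\mL=-(\sigma n)^{-1}\divv\sigma\nabla$ is self-adjoint in $L_2(\R^3,\sigma n\,dx)$.

\begin{thm}\label{thm:main}
Let $p\ge1$ and $\hat k>0$. For every $\hat\epsilon$ with sufficiently large contrast, there are a bounded Lipschitz domain $\Omega^+\subset\R^3$ with connected exterior, a circle $\mathcal C\subset\pd\Omega$, numbers $k_J\to\infty$, and functions $U_J$ in the domain of $\mL$, whose supports shrink to $\mathcal C$, such that
\[
 \|U_J\|_{L_2}=1,\qquad \|(\mL-k_J^2)U_J\|_{L_2}\le\exp(-k_J^p).
\]
\end{thm}

\begin{proof}
Sections~\ref{sec:ring}--\ref{sec:induction} lead to Proposition~\ref{prop:ring}. For each $J$, it provides a ring on a cylinder of radius $\varrho\approx16^J$, a wavenumber $k\approx1$, and a function $U$ of norm $\gtrsim1$ whose residual $PU$ has norm at most $\exp(-4^J16^{pJ})$ in $H^{-1}$. The ring is a Lipschitz graph over the cylinder, with constant independent of $J$. Both the ring and the support of $U$ lie within $\sqrt\varrho/2$ of a circle, radially and axially. The residual is there tested against functions with the symmetries of $U$. By averaging, it may be tested against all functions, at the cost of a power of $\varrho$.

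Dilate by $1/\varrho$, put $k_J=k\varrho$, and centre the ring at the axial coordinate $y=4\varrho^{-1/2}$ on the unit cylinder. The rings are then disjoint, and accumulate at the circle $y=0$. Let $\Omega^+$ be the solid cylinder $|y|<1$ with all the rings applied to its side. It is a Lipschitz domain.

Let $Z\in H^1(\R^3)$ solve $-\divv\sigma\nabla Z+\sigma nZ=PU$. Then $U-Z$ is in the domain of $\mL$, and $(\mL-k_J^2)(U-Z)=(1+k_J^2)Z$. Multiply $U-Z$ by a product of a radial and an axial cutoff, equal to $1$ on the ring and on the support of $U$. The cutoff can be chosen with vanishing normal derivative on $\pd\Omega$, so it preserves the domain of $\mL$, and the commutator acts only on $Z$. All losses are powers of $\varrho$. Normalizing, we obtain $U_J$ for all large $J$.
\end{proof}

\begin{thm}\label{thm:cons}
Let $p\ge1$, and take the obstacle from Theorem~\ref{thm:main} with exponent $p+2$.
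\begin{itemize}
\item[(a)] $\mathcal S(k_J)\ge\exp(k_J^p)$ for all large $J$.
\item[(b)] There is no constant $C$ such that
\[
 \|\cos(\tau\sqrt\mL)U\|_{L_2(B_R)}\le C(\log\tau)^{-1/p}\|U\|_{H^1}
\]
for all $\tau\ge2$ and all $U\in H^1$ supported in $B_R$.
\item[(c)] If $\mathcal O\subset B_R$ is open and $\overline{\mathcal O}\cap\mathcal C=\emptyset$, then the equation $\sigma n\,\pd_\tau u=\divv\sigma\nabla u+1_{\mathcal O}g$ in $B_R$, with Dirichlet conditions, is not null controllable in any time.
\end{itemize}
\end{thm}

For smooth interfaces, local energy decays at the rate corresponding to $p=1$ in (b) \cite{Bu,Be}. For null controllability across smooth interfaces, see \cite{LRR}.

\begin{proof}
Let $f=(\mL-k_J^2)U_J$. In each of $\Omega^\pm$, subtract from $U_J$ the outgoing free space solution of $(\Delta+k_\pm^2)u=-nf$. Its norm in $H^2(B_R)$ is at most $Ck_J^2\|f\|_{L_2}$. This leaves a solution of \eqref{eq:tp} of norm $\gtrsim1$, with data of that size, and (a) follows.

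By the spectral theorem, $\cos(\tau\sqrt\mL)U_J$ differs from $\cos(\tau k_J)U_J$ by at most $C\tau\|f\|_{L_2}/k_J$. Take $\tau\in(2\pi/k_J)\mathbf Z$ comparable to $\exp(k_J^{p+2})$. Since $\|U_J\|_{H^1}\lesssim k_J$, we get (b).

Similarly, the uncontrolled heat flow $u$ starting from $U_J$ differs from $e^{-\tau k_J^2}U_J$ by at most $C\tau\|f\|_{L_2}$. So $\|u(T)\|_{L_2}\gtrsim e^{-Tk_J^2}$, whereas $\|u\|_{L_2((0,T)\times\mathcal O)}\lesssim\exp(-k_J^3)$. This contradicts the observability inequality which is equivalent to null controllability.
\end{proof}

\section{The ring and its energy space}\label{sec:ring}

This section fixes notation and collects the estimates that we use. Let $\varrho$ be a large integer. The point with coordinates $(x,y,t)$ has angle $x/\varrho$, axial coordinate $y$ and radius $\varrho\pm t$. The sign is chosen so that $t<0$ is the side where $\sigma=\sigma_0$. The metric is
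\[
 w^2dx^2+dy^2+dt^2,\qquad w=1\pm t/\varrho .
\]
We only use $|t|\le\sqrt\varrho$, where $w$ is close to $1$. A \emph{profile} is a Lipschitz function $\phi(x,y)$ which is $\pi$-periodic in $x$ and even in $y$. It defines the interface $t=\phi$, with $\sigma=\sigma_0$ below and $\sigma=1$ above. A \emph{sheet} is a piece of a surface $t=a_1y+a_0$.

Let $\mH$ be the space of real $H^1$ functions which are even in $y$, vanish for $|t|\ge\sqrt\varrho$, and satisfy $u(x+\pi,y,t)=-u(x,y,t)$. Integrals are taken over one period. We write $\|u\|$ for the $H^1$ norm and $\|u\|_G$ for the $H^1(G)$ norm. Sets are described in the half plane $y\ge0$, and are understood to be rotated and reflected. Put
\[
 Q(u,v)=\int\sigma(\nabla u\cdot\nabla v-k^2nuv),\qquad Pu=Q(u,\cdot)\in\mH^* .
\]
We call $Pu$ the \emph{residual} of $u$. If it vanishes on $H^1_0(G)$, we call $u$ a \emph{solution} in $G$. The letter $C_0$ denotes absolute constants. The letter $C$ denotes constants which may depend on the materials and on the fixed parameters of the construction.

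We use the local boundedness theorem, Harnack's inequality and the Green function bounds for divergence form equations \cite{GT,LSW63}, and the smoothness of solutions up to a smooth interface \cite[Thm.~4.20]{McL}. We also need three standard estimates.

\emph{Coercivity.} Suppose $|\pd_x\phi|\le M$. Along the curves on which $y$ and $t-\phi$ are constant, $\sigma$ is constant. Wirtinger's inequality on these curves gives
\begin{equation}\label{eq:wirt}
 \int\sigma u^2\le C_M\int\sigma|\nabla u|^2,
\end{equation}
on each side of the interface, with $C_M$ independent of $\sigma_0$. Our profiles will satisfy $|\pd_x\phi|\le M$ outside a compact set $\mK$, the \emph{core}, and we will have $k^2\le\min(1/(2C_M),1/100)$. Hence
\begin{equation}\label{eq:coer}
 Q(u,u)\ge\|u\|^2/C\qquad\text{if $u$ vanishes on $\mK$.}
\end{equation}

\emph{Decay.} Let $u$ be a solution in a set $G$ where $\sigma$ does not depend on $x$. Suppose that $u$ contains only $x$-frequencies of modulus at least $\mu\ge1$. Testing with $u$ times an exponential weight gives
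\begin{equation}\label{eq:agmon}
 \|u\|_{G'}\le C\mu^{C}e^{-\mu\operatorname{dist}(G',\pd G)/2}\|u\|_G,\qquad G'\subset G .
\end{equation}
Parts of $\pd G$ on which $u$ vanishes may be disregarded.

\emph{Propagation of smallness.} Let $\Delta u+k'^2u=0$, with $k'\le k$, in a connected open set $\mathcal U$, and let $B'$ be a ball in $\mathcal U$. The three ball inequality \cite{ARRV}, applied to the harmonic function $e^{k'\tau}u$ of four variables, gives
\begin{equation}\label{eq:three}
 \sup_{\mathcal U'}|u|\le C_1e^{C_1kr}\big(\sup_{B'}|u|\big)^{\theta_1}\big(\sup_{\mathcal U}|u|\big)^{1-\theta_1},\qquad \mathcal U'\Subset\mathcal U .
\end{equation}
Here $r$ is the diameter of $\mathcal U$. The constants $C_1$ and $\theta_1>0$ depend only on the lengths and relative radii of chains of balls joining $B'$ to $\mathcal U'$.

On a sheet, let $Eu\in\R^3$ consist of the two tangential derivatives of $u$, in the angular and meridional unit directions, and the flux $\sigma\pd_\nu u$. For a solution, $Eu$ is the same from both sides.

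\begin{prop}\label{prop:cauchy}
There is an absolute $\theta\in(0,1)$ with the following property. Let $B\subset\R^3$ be a ball of radius $r$. Let $O\subset B$ be an open set on one side of the interface, such that $\frac23B\setminus O$ contains a ball of radius $r/10$. Assume that $B\cap\pd O$ lies on at most two sheets of the interface, within a rotation invariant subset $S$ of them. Let $v$ be a solution in a set $G$ which contains the unit neighbourhood of $O$, with $\|v\|_G\le1$, and assume that the interface is smooth within unit distance of $B\cap\pd O$. Then
\[
 \sup_{O\cap\frac23B}|v|\le C(1+r)e^{C_0kr}\big(\sup_S|Ev|\big)^\theta .
\]
\end{prop}

\begin{proof}
Since $v$ changes sign along each circle, $\mu=\sup_{B\cap\pd O}(|v|+r|\pd_\nu v|)$ is at most $C(1+r)\sup_S|Ev|$. Also $\mu+\sup_O|v|\le C(1+r)$. Extend $v$ from $O$ to $B$ by zero. The Helmholtz operator applied to this extension is a single plus a double layer on $B\cap\pd O$, with the Cauchy data as densities. Their potentials are bounded by $C_0(1+kr)\mu$, since almost every line meets a sheet at most twice. Subtracting them gives a Helmholtz solution in all of $B$, which is at most $C_0(1+kr)\mu$ on $B\setminus O$. Now apply \eqref{eq:three}.
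\end{proof}

\section{Absorption by small bumps}\label{sec:bumps}

This section shows how a field on a sheet can be used to cancel a much smaller source. A \emph{shape} is a $C^1$ function $h$, supported in the unit disc, with $|\nabla h|\le1$. To put a \emph{bump} of volume $s=\eta^3$ at a point $z$ of a sheet is to add $\eta h((x-x_z)/\eta,(y-y_z)/\eta)$ to the profile.

Blow up at $z$, with $w$ frozen. Let $\sigma^0$ be the coefficient for the flat interface, and $\sigma^h$ that for the interface with the bump. For $e\in\R^3$, let $L_e$ be the piecewise linear solution for $\sigma^0$ with $EL_e=e$. Let $\zeta_e$ be the decaying solution of $\divv\sigma^h\nabla(L_e+\zeta_e)=0$. The Green function bounds and Caccioppoli's inequality give
\begin{equation}\label{eq:corr}
 |\zeta_e(X)|\le C|e|/(1+|X|),\qquad \|\nabla\zeta_e\|_{L_2(|X|>R)}\le C|e|R^{-1/2}.
\end{equation}
The polarization tensor of the bump is the symmetric form
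\[
 \mM_h(e,e')=\int(\sigma^h-\sigma^0)\nabla(L_e+\zeta_e)\cdot\nabla L_{e'} .
\]

\begin{prop}\label{prop:span}
For each slope of the sheet and each $\sigma_0>1$, there are seven shapes whose pairs $(\int h,\mM_h)$ form a basis of $\R\oplus\operatorname{Sym}(3)$.
\end{prop}

\begin{proof}
Suppose that a linear relation holds for all these pairs. The signed volume and $\mM$ are defined for any bounded measurable modification of the lower half space. They are continuous under convergence in measure within a fixed ball.

Consider the image of the half space under a $C^1$ diffeomorphism $\Phi$ which is the identity outside a fixed ball. Both quantities are real analytic in $\Phi$. Indeed, pulling back gives the coefficient $\sigma^0\det(D\Phi)(D\Phi^{T}D\Phi)^{-1}$ and does not change the solution outside the ball, which determines $\mM$ by Green's formula. For $\Phi$ near the identity the image is a dilated bump. So the relation holds for every $\Phi$ isotopic to the identity.

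Pushing out a thin finger and inflating its end, we find that the relation holds for the union of the half space and a disjoint ellipsoid. Shrink the ellipsoid to a point. Then $\mM$ divided by the volume tends to the classical tensor with eigenvalues $(\sigma_0-1)/(1+(\sigma_0-1)d_i)$, see \cite{AK}. Its axes are arbitrary, and so are the numbers $d_i>0$ with $d_1+d_2+d_3=1$. Differences of such tensors span $\operatorname{Sym}(3)$: rotations give the trace free matrices, and the trace is not constant. Hence the relation is trivial.
\end{proof}

We take $w=1$ in Proposition~\ref{prop:span}. The same shapes then work uniformly for $w$ near $1$.

\begin{defn}
Let $S$ be a finite union of closed bands on sheets. Given $\delta>0$, put $\rho=\delta^{1/50}$ and $\bar s=\delta/\rho$. A \emph{net} on $S$, with parameter $\delta$ and frequency $m$, is a $\rho$-separated set $Z\subset S$ with a shape at each point. We require the configuration to be even and $\pi/m$-periodic in $x$. We also require that within distance $C\rho$ of each point of $S$ there are seven points of $Z$ carrying the shapes from Proposition~\ref{prop:span}, or carrying their mirror images.

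A \emph{setting} is a choice of volumes $s_z\in[0,2\bar s]$ for the points in $0\le x<\pi$, repeated periodically. The setting $s=\bar s$ is \emph{neutral}, and $s=0$ removes the bumps.
\end{defn}

In the rest of this section, $G$ is an open set disjoint from the core. It contains the $2$-neighbourhood of $S$, in which the interface consists only of the sheets carrying $S$ and their bumps. Let $Q^s$ be the form for the setting $s$. By \eqref{eq:coer}, each $u\in\mH$ has a unique \emph{replacement} $u^s\in u+H^1_0(G)$ which is a solution in $G$ for $Q^s$. It satisfies $\|u^s-u\|\le C\|u\|_G$ and
\begin{equation}\label{eq:sym}
 Q^s(u^s,v)=Q^s(u^s,v^s)=Q^s(u,v^s).
\end{equation}
Let $b>0$ be a small absolute constant. We assume that $m$, the area of $S$ and all constants $C$ are at most $\delta^{-b}$, and write $X\lessapprox Y$ for $X\le\delta^{-C_0b}Y$. In particular $\#Z\lessapprox\rho^{-2}$. With $[\sigma n]$ the value of $\sigma n$ below the interface minus that above, put
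\[
 B_z(u,v)=\mM_{h_z}\big(Eu^0(z),Ev^0(z)\big)-k^2[\sigma n]\,w(z)\Big(\int h_z\Big)u^0(z)v^0(z).
\]
The following is a version of the small inclusion expansions in \cite{CMV,AK}.

\begin{prop}\label{prop:expand}
For every setting $s$ and all $u,v\in\mH$,
\begin{gather}
 \|u^s-u^0\|\le\delta^{2/5}\|u\|_G,\label{eq:close}\\
 \Big|Q^s(u^s,v)-Q^0(u^0,v)-\sum_zs_zB_z(u,v)\Big|\le\delta^{1.05}\|u\|_G\|v\|_G.\label{eq:expand}
\end{gather}
\end{prop}

\begin{proof}
Let $\|u\|_G=\|v\|_G=1$ and $\eta=(2\bar s)^{1/3}$. Near $S$, the functions $u^0$ and $v^0$ have bounded derivatives on each side. The bumps have total volume $\lessapprox\eta^3\rho^{-2}\lessapprox\delta^{0.94}$. So $(Q^s-Q^0)(u^0,\cdot)$ has norm $\lessapprox\delta^{0.47}$, and \eqref{eq:close} follows from \eqref{eq:coer}.

Let $\tilde u$ be $u^0$ plus the correctors $\eta_z\zeta_{Eu^0(z)}((\cdot-z)/\eta_z)$, each cut off at distance $\rho/2$ from $z$. By \eqref{eq:corr}, one cutoff contributes at most $C\eta^2\rho^{-1/2}$ to the $Q^s$-residual of $\tilde u$. Freezing $w$, freezing $\nabla u^0$ on the bump, and the zero order terms contribute at most $C\eta^2$. The supports are disjoint, so $\|u^s-\tilde u\|\lessapprox\eta^2\rho^{-3/2}$.

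By \eqref{eq:sym}, we have $Q^s(u^s,v)-Q^0(u^0,v)=(Q^s-Q^0)(u^s,v^0)$, which is an integral over the bumps. Replacing $u^s$ by $\tilde u$ costs $\lessapprox\eta^2\rho^{-3/2}\cdot\eta^{3/2}\rho^{-1}\lessapprox\delta^{1.09}$. With $\tilde u$, the bump at $z$ contributes $s_zB_z(u,v)+O(\eta^4)$. Summing gives \eqref{eq:expand}.
\end{proof}

\begin{prop}\label{prop:absorb}
Let $c=\theta/200$, and let $b$ be small enough. Suppose that the net is neutral and that $PU=F+F'$. Let $A>0$, let $S'\subset S$ be rotation invariant, and assume the following.
\begin{itemize}
\item[(a)] $\|U\|_G\le\delta^{-b}A$, and $|F(v)|\le\delta^{1-b}A\|v\|_G$ for all $v$. Also $|F'(v)|\le\delta A\|v\|$ for $v\in H^1_0(G)$.
\item[(b)] In the unit neighbourhood $O$ of $S$ there is a solution $U^\natural$ for $Q^0$ with
\[
 |EU^\natural|+|\pd_xEU^\natural|\ge\omega A\ \text{ on }S',\qquad\|U-U^\natural\|_O\le\omega^2A,
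\]
where $\delta^b\le\omega\le1/C$ for a sufficiently large $C$.
\item[(c)] $|F(v)|\le\delta^{1-b}A(\sup_{S'}|Ev|)^\theta$ for all solutions $v$ in $G$ for $Q^0$ with $\|v\|_G=1$.
\end{itemize}
Then there is a setting $s$ such that $\|U^s-U\|\le\delta^{1/3}A$ and
\[
 Q^s(U^s,v)=F'(v^{\bar s})+R(v),\qquad|R(v)|\le\delta^{1+c}A\|v\|_G .
\]
\end{prop}

\begin{proof}
We may take $A=1$. By (a) and \eqref{eq:close}, $\|U^s-U\|\le\delta^{1/3}$ for every setting. In particular $\|U^0-U^\natural\|_O\le2\omega^2$. By regularity, $|EU^0|+|\pd_xEU^0|\ge\omega/2$ on $S'$.

(i) Let $v$ be as in (c), put $\mu=\max_z|B_z(U,v)|$, and fix $z_0\in S'$. Let $z_1$ be its translate by $\rho^{1/2}$ in $x$. By Taylor's formula, $|EU^0|\gtrapprox\rho^{1/2}$ at one of $z_0$ and $z_1$. Take linear combinations of seven nearby forms $B_z$. By Proposition~\ref{prop:span}, at that point
\[
 |\mathcal A(EU^0,Ev)|\lessapprox\mu+\rho\quad\text{for every symmetric $\mathcal A$ with }|\mathcal A|\le1 .
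\]
Hence $|EU^0||Ev|\lessapprox\mu+\rho$ there. Since $Ev$ is Lipschitz, $|Ev(z_0)|\lessapprox\rho^{1/2}(\mu/\rho+1)$. Now (c) gives
\[
 |F(v)|\lessapprox\delta\rho^{\theta/2}\big(\rho^{-1}\max_z|B_z(U,v)|+\|v\|_G\big),
\]
and by homogeneity this holds for all solutions $v$ in $G$ for $Q^0$.

(ii) The Hahn--Banach theorem gives numbers $\tau_z$ with $\sum|\tau_z|\lessapprox\bar s\rho^{\theta/2}$ and
\[
 \Big|F(v^0)+\sum_z\tau_zB_z(U,v)\Big|\lessapprox\delta\rho^{\theta/2}\|v\|_G,\qquad v\in\mH .
\]
If $b$ is small, then $s_z=\bar s+\tau_z$ is a setting. Apply \eqref{eq:expand} to $s$ and to $\bar s$, subtract, and use \eqref{eq:sym}. This gives
\[
 Q^s(U^s,v)=F(v^{\bar s})+F'(v^{\bar s})+\sum_z\tau_zB_z(U,v)+O(\delta^{1.05-b}\|v\|_G).
\]
By \eqref{eq:close} we may replace $F(v^{\bar s})$ by $F(v^0)$. Since $\rho^{\theta/2}=\delta^{2c}$, the result follows for small $b$.
\end{proof}

Note that $v\mapsto F'(v^{\bar s})$ has norm at most $C\|F'\|$, and is supported in the union of $\overline G$ and the support of $F'$.

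\section{The reference interface}\label{sec:geometry}

This section describes the ring with all its nets neutral. The constants $b$, $c$ and $\theta$ are now fixed. Let $K\ge16^p$ be an odd integer, and put $\kappa=c^2/(12K)$. Let $I$ be the least integer with $\kappa(1+c/2)^I\ge5/2$, and put
\[
 T=10(I+1),\qquad T_i=T+10i .
\]
The remaining parameters are chosen in the following order, each in terms of those before it:
\begin{equation}\label{eq:order}
\begin{gathered}
 \alpha\text{ small},\quad m_0\text{ odd and large},\quad\varepsilon\text{ small},\quad L\text{ large},\\
 L_0\text{ large},\quad\sigma_0\text{ large},\quad\ell_0\text{ large}.
\end{gathered}
\end{equation}
The number of stages $J$ is arbitrary. The constants $C$ do not depend on $\ell_0$, on $J$, or on the stage.

At stage $j=0,\dots,J$ we use
\[
 \ell=4^j\ell_0,\quad\xi=K^j,\quad m=m_0\xi,\quad D=\ell/m_0,\quad d=\alpha D,\quad N=\xi\ell/100 .
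\]
We attach the index $j$ when needed. Thus
\begin{equation}\label{eq:rel}
 mD=100N,\quad md=100\alpha N,\quad\xi D=100N/m_0,\quad N_{j+1}=4KN_j .
\end{equation}
Since $\ell$ and $m$ are $O(N)$ and $\ell_0$ is chosen last, constants and powers of $\ell$ and $m$ are absorbed by any fixed positive power of $e^N$. We use this without comment. We take $\varrho=\lceil(10T\ell_J)^2\rceil$.

The profile is zero except for the following features.
\begin{itemize}
\item \emph{The core.} On each square $l\pi/m_0\le x\le(l+1)\pi/m_0$, $|y|\le\pi/(2m_0)$, we put a pyramid of height $L_0$. We set $\mK=\{y\le1,\ |t|\le L_0+1\}$.

\item \emph{The zigzags.} At each stage $j\ge1$, the profile is piecewise linear between the nodes $y=\ell(1+l\varepsilon)$, $0\le l\le4I+5$. It vanishes at the first and last nodes. At the nodes $l=4i-3,\dots,4i$ it equals $T_i\ell$, $-T_i\ell$, $T_i\ell$, $-T_i\ell$, for $i=1,\dots,I+1$. Let $\Sigma^1_i$, $\Sigma^2_i$, $\Sigma^3_i$ be the sheets ending at the first three of these nodes. We assume $(4I+6)\varepsilon\le1/10$.

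\item \emph{The gratings.} A grating of frequency $m$ on an interval is obtained by adding $(L/m)\sin^2(mx)$ to the profile there, with a linear cutoff over a length $1/m$ in $y$ at each end. At stage $j\ge1$ we put gratings on the part $|t|\le(T_i-1)\ell$ of $\Sigma_i^3$, for $i\le I$, and on the flat intervals
\[
 [\,3\ell_{j-1}+D_{j-1},\ \ell(1-\varepsilon)\,]\quad\text{and}\quad[\,\ell(1+(4I+6)\varepsilon),\ 3\ell\,].
\]
At stage $0$ there is one grating, on $[1,3\ell_0]$.

\item \emph{The shielding nets.} Put $\delta_1=e^{-\kappa N}$ and $\delta_{i+1}=\delta_i^{1+c/2}$. For $j\ge1$ and $i\le I$, let $S_i$ consist of the part $|t|\le(T_i-2)\ell$ of $\Sigma^2_i$ and the part $(T_i-8)\ell\le t\le(T_i-2)\ell$ of $\Sigma_i^1$. It carries a net with parameter $\delta_i$ and frequency $m$.

\item \emph{The hand-over nets.} For $j<J$ there are two nets in the flat gap $3\ell<y<3\ell+D$. The first lies on $S^e=\{|y-y_e|\le d\}$, where $y_e=3\ell+2d$, and has parameter $e^{-N}$ and frequency $m$. The second lies on $S^h=\{|y-y_h|\le d\}$, where $y_h=3\ell+D-2d$, and has parameter $e^{-cN/2}$ and frequency $Km$. We put
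\[
 G^e=\{|y-y_e|<3d/2,\ |t|<d\},\qquad G^h=\{|y-y_h|<3d/2,\ |t|<d\}.
\]
\end{itemize}
For all settings of the nets, the Lipschitz constant of the profile is bounded independently of $J$. Outside the core we have $|\pd_x\phi|\le M=L+1$.

Finally, define the boxes
\[
 \mathcal B_j=\{3\ell_{j-1}+D_{j-1}/2<y<3\ell+D/2,\ |t|<3T\ell\},
\]
with no lower bound on $y$ when $j=0$. In $\mathcal B_j$ the reference profile is even and $\pi/m$-periodic in $x$. We call a function \emph{$m$-symmetric} if it is odd in $x$ and changes sign under $x\mapsto x+\pi/m$. Such a function vanishes on the walls of the \emph{cell} $0<x<\pi/m$.

\section{The core resonance}\label{sec:core}

This section chooses the wavenumber, and shows that one tuning parameter keeps the core resonant. Fix a smooth $\psi_0(y,t)\ge0$, supported near $(1/2,0)$ and positive at that point. For small $\vartheta$, move the interface by $t\mapsto t+\vartheta\psi_0$. Pulling back, we regard $Q$ as a form on $\mH$ which depends smoothly on $\vartheta$. Its derivative $\dot Q$ involves only values in $\mK$.

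Let $k^2$ be the minimum of $\int\sigma|\nabla u|^2/\int\sigma nu^2$ over $m_0$-symmetric $u\in H^1_0(\mathcal B_0)$, for the reference profile. Let $V_0$ be the minimizer which is positive in the cell and has $\|V_0\|=1$.

\begin{prop}\label{prop:core}
With the parameters chosen as in \eqref{eq:order}, we have $k\approx1/L_0$, and $V_0\ge1/C$ on a fixed ball in the core. There is $\gamma>0$, independent of $\ell_0$ and $J$, such that the following holds for all settings of the nets, all $|\vartheta|\le\gamma$, and all $U$ with $\|U-V_0\|_\mK\le\gamma$. For each $f\in\mH^*$ there are $Y\in\mH$ and $\tau\in\R$ with
\begin{equation}\label{eq:solve}
 Q(Y,\cdot)+\tau\dot Q(U,\cdot)=-f,\qquad\|Y\|+|\tau|\le C\|f\| .
\end{equation}
\end{prop}

\begin{proof}
Consider first the model with $w=1$, the pyramids, and a grating of frequency $m_0$ on all of $|y|\ge1$. Let $k_0^2$ be the infimum of the Rayleigh quotient over $m_0$-symmetric functions. By \eqref{eq:wirt}, the spectrum below $1/C_M$ is discrete. Let $n_0$ be the value of $n$ in the pyramids. We let $L_0\to\infty$ with $\sigma_0\ge L_0^3$.

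(i) The quotient $\int_0^1(1-\tau)^2|g'|^2/\int_0^1(1-\tau)^2|g|^2$, with $g(0)=0$, has the simple eigenvalues $\pi^2,4\pi^2,\dots$. Take test functions $g(t/L_0)$ in a pyramid, with $g$ vanishing near $0$, and cut them off where $\sigma=1$. This gives $\limsup n_0L_0^2k_0^2\le\pi^2$.

Conversely, let $u$ have Rayleigh quotient $O(L_0^{-2})$. The part of $\int\sigma nu^2$ outside the pyramids is then a fraction $O(L_0^{-2})$ of the whole. Above the interface this follows from $\int|u|^2\le\int|\pd_xu|^2$. Below it, this follows from \eqref{eq:wirt} for the profile without pyramids, which also bounds the trace on their bases. Rescale $t=L_0\tau$ and normalize. On each pyramid the functions are bounded in $H^1$. Along a subsequence they converge in $L_2$ to a function of $\tau$ alone which vanishes at $\tau=0$.

Split the complexified space into the Bloch classes $u(x+\pi/m_0)=\lambda u(x)$, where $\lambda^{m_0}=-1$. In each class, the limit is determined by its restriction to one pyramid. So the second eigenvalue of each class is at least $(4\pi^2-o(1))/(n_0L_0^2)$, which exceeds $k_0^2$. The same argument gives $n_0L_0^2k_0^2\to\pi^2$. Let $U_*$ be the normalized positive minimizer.

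(ii) Suppose that $k_0^2$ is an eigenvalue in the class $\lambda$. By (i) it is the lowest one, and it is simple. Extend $U_*$ from one cell with the multiplier $\lambda$. The extension has Rayleigh quotient $k_0^2$, so it is an eigenfunction. Matching normal derivatives on the cell walls forces $\lambda=-1$. Hence the kernel of the model operator is spanned by $U_*$.

Hadamard's formula gives
\[
 \dot Q(U_*,U_*)=\int_{t=0}\psi_0\Big((\sigma_0-1)|\nabla_{x,y}U_*|^2+(1-\sigma_0^{-1})|\sigma\pd_tU_*|^2-k_0^2[\sigma n]U_*^2\Big).
\]
This is positive, by Wirtinger's inequality in $x$. The Fredholm alternative therefore gives
\begin{equation}\label{eq:apriori}
 \|v\|\le C\big(\|Pv\|+|\dot Q(U,v)|\big)
\end{equation}
for the model, with $U=U_*$.

(iii) The actual profile agrees with the model for $|y|+|t|\le\ell_0$, and $w\to1$ as $\ell_0\to\infty$. Use a partition of unity on the scale $\ell_0$, whose commutators with $P$ are $O(1/\ell_0)$, and use \eqref{eq:coer} on the outer piece. This shows that $k\to k_0$ and $V_0\to U_*$ as $\ell_0\to\infty$, uniformly in $J$. It also shows that \eqref{eq:apriori} holds for the actual form, once $\gamma$ is small and $\ell_0$ is large. Now \eqref{eq:solve} follows by duality.
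\end{proof}

We take $L_0$ so large that $k$ meets the requirements of Section~\ref{sec:ring}, and that the factors $e^{C_0k\ell}$ from Proposition~\ref{prop:cauchy} are at most $e^{b\kappa N/2}$.

\section{Carriers and seeds}\label{sec:carrier}

This section constructs the two kinds of waves that we need. Both are defined for the reference profile.

Let $j\ge1$. A \emph{carrier} of amplitude $A$ is the solution $V\in H^1_0(\mathcal B_j)$ of the problem with source $A\psi\sin(mx)$. Here $\psi(y,t)$ is the indicator function of the disc of radius $r/10$ centred at $(y_1,r/4)$, where $r=e^{-2\alpha N_{j-1}}$ and $y_1$ is a point of $S^h_{j-1}$. For $j=0$ the carrier is $V_0$, with $A=1$ and no source. We extend carriers by zero.

\begin{prop}\label{prop:carrier}
A carrier satisfies $\|V\|\le CA$, and $PV$ differs from its source by at most $e^{-4N}A$. Let $S$ be one of the sets $S_1,\dots,S_I,S^e$ of stage $j$, and let $O$ be its unit neighbourhood. Then there is a solution $V^\natural$ in $O$, for the profile with this net removed, such that
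\[
 |EV^\natural|+|\pd_xEV^\natural|\ge\delta_1^bA\ \text{ on }S,\qquad\|V-V^\natural\|_O\le\delta_1^{1/3}A .
\]
\end{prop}

\begin{proof}
(i) The bound on $\|V\|$ follows from \eqref{eq:coer}. By uniqueness $V$ is $m$-symmetric, and by the maximum principle it is positive in the cell. Within distance $D/10$ of $\pd\mathcal B_j$ there are no sources, gratings or nets. So \eqref{eq:agmon} and \eqref{eq:rel} bound the residual caused by the extension by $CN^Ce^{-5N}A$.

(ii) We bound $V$ from below on the midplane $x=\pi/(2m)$. Comparison with the Green function of a ball of radius $1/m$ gives $V\ge Ar^2/C$ near the source. For $j=0$ we start instead from the core.

Consider a path of length $\Lambda$ which keeps the distance $1/m$ from the interface, except on parts of total length $C/m$. By Harnack's inequality, $V$ drops along it by at most a factor $Ce^{C_0m\Lambda}$.

Along a grating the loss is much smaller. Let $\tau$ be the height above the underlying sheet in units of $L/m$, so that the tooth in the cell is $0<\tau<\sin^2(mx)$. Let $L_*/m$ be its depth normal to the sheet. Then $L_*\ge\varepsilon L/(5T)$. Put
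\[
 \chi=\chi_1(mx)\chi_2(\tau)\chi_3 .
\]
Here $\chi_1\in C_0^\infty(0,\pi)$ equals $1$ on $[\pi/6,5\pi/6]$, and $\chi_2\in C^\infty_0(1/3,2/3)$ equals $1$ on $[0.4,0.6]$. The factor $\chi_3$ is a cutoff in arc length, equal to $1$ except within $C/m$ of the ends of the grating. Since $\divv\sigma\nabla V\le0$ in the cell, testing with $\chi^2/V$ gives
\[
 \int\sigma\chi^2|\nabla\log V|^2\le4\int\sigma|\nabla\chi|^2 .
\]
The derivative of $\chi_1$ contributes only where $\sigma=1$. For a grating of length $\Lambda$, the right side is therefore at most $C_0\sigma_0L_*\Lambda(L_*^{-2}+\sigma_0^{-1})+C/m$. On the left we keep the prism $|mx-\pi/2|<1/10$, $0.4<\tau<0.6$, in which $\sigma=\sigma_0$. By the Cauchy--Schwarz inequality, the mean of $\log V$ over a cross section of the prism varies by at most
\[
 C_0m\Lambda(L_*^{-1}+\sigma_0^{-1/2})+C\sqrt{m\Lambda}.
\]
By Harnack's inequality, this mean differs from the point values by at most $C$.

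Every point of $S$ is reached from the source as follows. We travel along gratings of total length at most $C_0IT\ell$. We enter the first grating, and leave the last one for $S^e$, by paths of length at most $C_0d$. We cross between gratings, and from $\Sigma_i^3$ to $S_i$, by paths of total length at most $C_0I\varepsilon\ell$. Since $m\ell=100m_0N$, the total loss, including the factor $r^2$, is at most
\[
 \exp\Big(C_0\big(\alpha+m_0I\varepsilon+m_0IT(L_*^{-1}+\sigma_0^{-1/2})\big)N+C\sqrt N\Big).
\]
By \eqref{eq:order} we can make this at most $e^{b\kappa N/2}$. So $V\ge\delta_1^{b/2}A$ near $S$ on the midplane.

(iii) Let $V^\natural$ be the replacement of $V$ in the $\sqrt\ell$-neighbourhood of $S$, with the net removed. The bound on $V-V^\natural$ follows from \eqref{eq:close}. Moreover $V^\natural$ is $m$-symmetric and positive in the cell. Write
\[
 V^\natural=\sum_{l\text{ odd}}a_l(y,t)\sin(lmx).
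\]
Positivity gives $|a_l|\le la_1$. By (ii) and Harnack's inequality, $a_1\ge\delta_1^{b/2}A/C$ on $S$. The ratio $q_l=a_l/a_1$ solves
\[
 \divv(\sigma wa_1^2\nabla q_l)=(l^2-1)m^2\sigma w^{-1}a_1^2q_l
\]
in the $(y,t)$-plane. On a disc of radius $1/m$, the function $a_1$ is comparable to a constant. Hence for $l\ge3$, the value of $|q_l|$ at the centre is at most $\min(1-1/C,Cl^{-10})$ times its supremum on the disc. The first bound is the strong maximum principle, and the second follows by iterating Caccioppoli's inequality. We can apply this about $m\sqrt\ell$ times in succession. So $\sum_{l\ge3}l^2|q_l|\le1/10$ on $S$ when $\ell_0$ is large. Therefore $|\pd_xV^\natural|+|\pd_x^2V^\natural|\ge a_1/2$ on $S$.
\end{proof}

The next wave, the \emph{seed}, crosses the gap between two gratings without exciting the slowly decaying modes of either.

\begin{prop}\label{prop:seed}
Let $j<J$ and $\omega=e^{-\alpha N}$. There is $W\in\mH$, supported in $\{|y-3\ell|\le\ell/2,\ |t|\le\ell\}$, with $\|W\|\le C$ and the following properties.
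\begin{itemize}
\item[(a)] $PW=f+f'$, where $\|f'\|\le e^{-2N}$, and $f$ is a function bounded by $C$ and supported within distance $C$ of $(y,t)=(y_e,d/4)$. Moreover $W$ is a solution in $G^h$.
\item[(b)] Let $W^0$ be the replacement of $W$ in $G^h$, with the net removed. There is $y_1$ with $|y_1-y_h|\le d/2$ such that $|EW^0|+|\pd_xEW^0|\ge\omega$ on $S'=\{t=0,\ |y-y_1|\le\omega^2\}$.
\end{itemize}
\end{prop}

\begin{proof}
We construct a complex wave, and take its real part at the end. Work in the strip $|t|<\ell$, $y\in\R$, with Dirichlet conditions. Keep the reference profile in the gap, and continue the two adjacent gratings to $y=\pm\infty$. This profile is $\pi/m$-periodic. We use the Bloch class of functions with $x$-frequencies in $\xi+2m\mathbf Z$, on which $Q$ is coercive.

(i) Beyond each end of the gap, the equation reads $\pd_y^2W=\mathcal AW$, where $\mathcal A$ is a positive self-adjoint operator in $(x,t)$. It has at most $q_0$ eigenvalues below $\xi^2/4$, with $q_0$ independent of $\ell_0$ and $j$. Indeed, outside the layer $0\le t\le L/m$ its form is at least $\xi^2/2$ times the mass. One period of the layer becomes a fixed rectangle after dilation by $m$, so Neumann bracketing gives the bound.

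Fix a smooth $\psi\ge0$, not zero, supported in the disc of radius $1/10$. Let $W$ be the solution with source
\[
 f=e^{i\xi x}\sum_{q=0}^{2q_0}c_q\,\psi\big(\xi(y-y_e)-q,\ \xi(t-d/4)\big),\qquad\sum|c_q|^2=1 .
\]
Choose the $c_q$ so that $W$ is orthogonal to all these low eigenfunctions on the two cross sections at unit distance outside the gap. This is possible, since there are at most $2q_0$ linear conditions. Then $W$ decays like $e^{-\xi|y-3\ell|/2}$ along both gratings, apart from a factor $Ce^{\xi(D+1)}$. By \eqref{eq:agmon} it decays at the same rate in $t$. Cut off $W$ where $0.4\ell\le|y-3\ell|\le0.5\ell$, and extend it by zero across $|t|=\ell$. Since $\xi\ell=100N$, this gives (a).

(ii) By Parseval's formula there is $\zeta\in[-\pi\xi,\pi\xi]$ with $|\sum c_qe^{i\zeta q/\xi}|\ge1$. Above the interface, take the Helmholtz solution $v=e^{-i\xi x+i\zeta y}\beta(t)$ with $\beta(d/4)=1$ and $\beta'(d/4)=0$. Then $1\le\beta\le e^{5\xi|t-d/4|}$ and $|\int fv|\ge\xi^{-2}/C$. Apply Green's formula to $W$ and $v$, with a cutoff on the disc of radius $d/8$ about $(y_e,d/4)$. It shows that $|W|\ge N^{-C}e^{-\xi d}$ somewhere in the annulus with radii $d/20$ and $d/7$.

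Now use \eqref{eq:three}, with chains of balls of radius comparable to $d$ which stay above the interface and avoid the source. Their length depends only on $\alpha$. So $|W|\ge N^{-C}e^{-C_\alpha\xi D}$ somewhere within distance $d/20$ of $(y_h,d/4)$, where $C_\alpha$ depends only on $\alpha$. By \eqref{eq:close} and \eqref{eq:rel}, if $m_0$ is large, the same holds for $W^0$. Apply Proposition~\ref{prop:cauchy} to the upper halves of balls of radius $d/2$ centred on $y=y_h$, $t=0$. After increasing $m_0$ in terms of $\alpha$, we find $y_1$ with $|EW^0|\ge e^{-\alpha N/2}$ at some point of the circle $y=y_1$.

(iii) All frequencies of $W^0$ other than $\xi$ have modulus at least $m$. By \eqref{eq:agmon}, on $S^h$ we have
\[
 EW^0=e^{i\xi x}\mathbf b(y)+O(N^Ce^{-25\alpha N}),
\]
and the error has an $x$-derivative of the same size. The vector $\mathbf b$ has a bounded derivative, so $|\mathbf b|\ge2\omega$ on $S'$. Finally,
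\[
 |\re(e^{i\xi x}\mathbf b)|+|\pd_x\re(e^{i\xi x}\mathbf b)|\ge|\mathbf b| .
\]
So the real part of $W$, reflected evenly in $y$, satisfies (b).
\end{proof}

\section{Hand-over and shielding}\label{sec:induction}

This section completes the construction. We say that $U\in\mH$ is \emph{in state $j$} if the following hold.
\begin{itemize}
\item The profile differs from the reference profile only by the value of $\vartheta$ and by the settings of nets in $y\le2\ell$.
\item $U$ is supported in $\{y\le3\ell+D/2,\ |t|\le3T\ell\}$. For $y\ge2\ell$ it equals a carrier $V$ of stage $j$, with amplitude $A\le1$.
\item $\|PU\|\le e^{-2N}A$.
\end{itemize}
By Proposition~\ref{prop:carrier}, $V_0$ is in state $0$. Put
\[
 \mathcal R_j=\{y\le0.9\ell,\ |t|\le0.9T\ell\}.
\]

\begin{prop}\label{prop:hand}
Let $U$ be in state $j<J$. By setting the two hand-over nets, and changing $U$ outside the core, we can arrange the following. Outside $\mathcal R_{j+1}$, $U$ equals a carrier of stage $j+1$ with amplitude $A'=e^{-(1+c/2)N}A$. Moreover $PU=f+f'$, where $f$ is supported in $\mathcal R_{j+1}$ and
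\[
 \|f\|\le e^{-\kappa N_{j+1}}A',\qquad\|f'\|\le Ce^{-4N_{j+1}}A' .
\]
\end{prop}

\begin{proof}
(i) Add $e^{-N}AW$ to $U$, where $W$ is the seed. Apply Proposition~\ref{prop:absorb} in $G^e$, with $\delta=e^{-N}$, and with $F$ equal to $e^{-N}A$ times the source of $W$. Hypothesis (a) is clear. Hypothesis (b) follows from Proposition~\ref{prop:carrier}, with $\omega=\delta_1^b$. Hypothesis (c) follows from Proposition~\ref{prop:cauchy}, for the upper halves of balls of radius $d/2$ centred on $y=y_e$, $t=0$. The new residual has norm at most $2e^{-(1+c)N}A$. In $G^h$ we have $U=e^{-N}AW$.

(ii) Add the carrier $V'$ of stage $j+1$ with amplitude $A'$, whose source is placed at the point $y_1$ from Proposition~\ref{prop:seed}. Apply Proposition~\ref{prop:absorb} in $G^h$, with $\delta=e^{-cN/2}$, with $e^{-N}A$ in place of $A$, and with $F$ equal to the source of $V'$. Hypothesis (a) holds since $A'=\delta e^{-N}A$. Hypothesis (b) holds with $U^\natural=e^{-N}AW^0$ and $\omega=e^{-\alpha N}$, by Proposition~\ref{prop:seed} and \eqref{eq:close}, as we may assume $\alpha\le bc/2$. Hypothesis (c) follows from Proposition~\ref{prop:cauchy}, for balls of radius $r=\omega^2$ centred on $y=y_1$, $t=0$.

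Let $f'$ be the part of the new residual which comes from $\pd\mathcal B_{j+1}$. The rest is supported in $\mathcal R_{j+1}$, and has norm at most
\[
 Ce^{-(1+c)N}A+\delta^cA'\le e^{-c^2N/3}A'=e^{-\kappa N_{j+1}}A' .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:shield}
Let $U$ be as in the conclusion of Proposition~\ref{prop:hand}, and rename $j+1$ as $j$ and $A'$ as $A$. Assume $|\vartheta|+\|U-V_0\|_\mK\le\gamma/2$. By setting the shielding nets of stage $j$, and changing $\vartheta$ and $U$, we can bring $U$ to state $j$. The changes in $\vartheta$, and in $U$ on $\mK$, are at most $C\delta_1$.
\end{prop}

\begin{proof}
For $i=1,\dots,I+1$, let $\mathcal D_i$ be the region $|t|<(T_i-5)\ell$ between the plane $y=0$ and the sheet $\Sigma^2_i$. Its boundary consists of a part of $\Sigma_i^2$ and two cross-cuts $t=\pm(T_i-5)\ell$. Let $V$ be the carrier. We prove by induction on $i$ that we can achieve $PU=f+f'$, with $f$ supported in $\overline{\mathcal D_i}$, and
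\begin{equation}\label{eq:ind}
 \|f\|\le\delta_iA,\qquad\|f'\|\le Ce^{-4N}A,\qquad\|U-V\|_{\mathcal R_j^c}\le C\delta_1^{1/3}A .
\end{equation}
This holds for $i=1$. Assume it for some $i\le I$.

(i) Choose a fixed $\varepsilon'>0$ so small that a ball of radius $5\varepsilon'\ell$ centred on $S_i$ meets no other sheet and no grating. Let $\chi$ be a smooth cutoff which equals $1$ near $\overline{\mathcal D_i}$ and vanishes at distance $\varepsilon'\ell$ from it. Take $Y$ and $\tau$ from \eqref{eq:solve}. Replace $U$ by $U+\chi Y$, and $\vartheta$ by $\vartheta+\tau$. This replaces $f$ by
\[
 F(v)=Q(\chi Y,v)-Q(Y,\chi v)=\int\sigma\,\nabla\chi\cdot(Y\nabla v-v\nabla Y),
\]
plus a term of norm at most $C\|f\|^2$ supported in the core.

(ii) Let $G=\mathcal D_{i+1}\setminus\mathcal R_j$. Let $v$ be a solution in $G$, with the net on $S_i$ removed and $\|v\|_G=1$. We claim that
\begin{equation}\label{eq:obs}
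 |v|\le C\ell e^{C_0k\ell}\big(\sup_{S_i}|Ev|\big)^\theta\quad\text{within distance $2\varepsilon'\ell$ of }\pd\mathcal D_i .
\end{equation}
This follows from Proposition~\ref{prop:cauchy} in four cases.
\begin{itemize}
\item Near $\Sigma_i^2$, use both sides of balls of radius $4\varepsilon'\ell$ centred on that sheet.
\item Near the upper cross-cut, from $y=0$ to $\Sigma_i^1$, use balls of radius $1.9\ell$ centred where the cross-cut meets $\Sigma_i^1$. Let $O$ be the part on the inner side of that sheet. It contains no interface, since all earlier features have height at most $(T_i-9)\ell$, and the mirror image of the zigzag lies in $y\le-\ell$.
\item Near the rest of the upper cross-cut, use balls of radius $\ell$ with the same centres. Let $O$ be the part between $\Sigma_i^1$ and $\Sigma_i^2$.
\item Near the lower cross-cut, use balls of radius $1.9\ell$ centred where it meets $\Sigma_i^2$. Let $O$ be the part on the inner side of that sheet.
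\end{itemize}
In each case the boundary of $O$ inside the ball lies in $S_i$. So \eqref{eq:obs} holds, with the absolute exponent $\theta$.

(iii) Apply Proposition~\ref{prop:absorb} in $G$, with $\delta=\delta_i$ and $S'=S=S_i$. Hypothesis (a) follows from \eqref{eq:ind}, since $\delta_i\ge e^{-5N/2}$. Hypothesis (b) follows from \eqref{eq:ind} and Proposition~\ref{prop:carrier}, with $\omega=\delta_1^b$. Hypothesis (c) follows from \eqref{eq:obs} and Caccioppoli's inequality. Thus $F$ is replaced by a functional supported in $\overline{\mathcal D_{i+1}}$, of norm at most $\delta_i^{1+c}A$. Since $\delta_i^{1+c}+C\delta_i^2\le\delta_{i+1}$, we obtain \eqref{eq:ind} for $i+1$.

After $I$ steps we have $\delta_{I+1}\le e^{-5N/2}$, so $\|PU\|\le e^{-2N}A$. All changes were made in $\{y<2\ell,\ |t|<3T\ell\}$.
\end{proof}

\begin{prop}\label{prop:ring}
Let $p\ge1$ and $\hat k>0$, and let $\sigma_0$ be sufficiently large. For every $J$ there are an integer $\varrho\approx16^J$, a wavenumber $k\approx1$, a profile $\phi$, and $U\in\mH$ with
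\[
 \|U\|_{L_2}\gtrsim1,\qquad\|PU\|\le\exp(-4^J16^{pJ}).
\]
The profile vanishes for $|y|\ge\sqrt\varrho/2$, it satisfies $|\phi|\le\sqrt\varrho/2$, and $U$ is supported in $|y|,|t|\le\sqrt\varrho/2$. The Lipschitz constant of $\phi$, and all implicit constants, are independent of $J$.
\end{prop}

\begin{proof}
Start from $V_0$, and apply Propositions~\ref{prop:hand} and \ref{prop:shield} alternately. The total change in the core is at most $C\sum_je^{-\kappa N_j}$. For large $\ell_0$ this is less than $\gamma/2$, and it is small compared with the $L_2$ norm of $V_0$ on the core. We reach state $J$, and $N_J\ge(4K)^J\ge4^J16^{pJ}$. Finally, we undo the pull-back by $t\mapsto t+\vartheta\psi_0$.
\end{proof}

We end with a remark on the scope of the construction. The large contrast is needed twice: to make the loss along the gratings small, and to give the core a resonance below the radiation threshold. The required contrast depends on $\hat k$, so the non-magnetic relation $\hat\epsilon=\hat k^2$ is not covered. The angular variable is essential, and positivity of the carriers is a scalar property. The corresponding questions in two dimensions, and for Maxwell's equations, are therefore left open.

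\end{document}
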